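\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cM{\mathcal{M}}
\def\cD{\mathcal{D}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\def\eps{\varepsilon}

\title{A short proof that horocycle orbits equidistribute along semi-primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Forni, Kanigowski and Radziwi\l\l{} that non-periodic horocycle orbits are equidistributed along products of two primes. The only dynamical inputs are the classical rates of mixing and of equidistribution for a single horocycle flow, and the lattice need not be arithmetic.
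\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Bourgain \cite{Bo}, the ergodic averages of an $L^2$ function along the primes converge at almost every point. Much less is known when one asks for convergence at \emph{every} point. The usual approach goes through the sums
$$
\sum_{n} f(T^{dn}x)\quad\text{(type I)}\qquad\text{and}\qquad \sum_n f(T^{d_1n}x)\overline{f(T^{d_2n}x)}\quad\text{(type II)},
$$
which have to be estimated with a rate, for $d,d_1,d_2$ growing with the length of the sum.

This paper is about the horocycle flow $(h_t)$ on $X=SL(2,\R)/\Gamma$, where $\Gamma$ is a lattice. Each orbit is either periodic or equidistributed for the Haar probability measure $\mu_X$ \cite{DS}, and rates of equidistribution are given in \cite{FF,Str}. Type I sums were bounded by Venkatesh \cite{Ve}. They led to the non-concentration theorems at prime times of Sarnak and Ubis \cite{SU} and Streck \cite{Stre}, and to the results of McAdam \cite{McA} on almost primes. For fixed $d_1,d_2$, Bourgain, Sarnak and Ziegler \cite{BSZ} treated type II sums by means of Ratner's classification of joinings \cite{Ra1}, which gives no rate. For arithmetic $\Gamma$, a polynomial rate of equidistribution in $X\times X$ was obtained by Lindenstrauss, Mohammadi and Wang \cite{LMW} (see \cite{LMY} for more factors). Starting from that theorem, Forni, Kanigowski and Radziwi\l\l{} \cite{FKR} proved a \emph{semi-prime number theorem} (SPNT) for co-compact arithmetic lattices and for $SL(2,\Z)$.

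We prove their two theorems without using any equidistribution or rigidity theorem on $X\times X$. Arithmeticity plays no role in the argument, so we state the results without it. Throughout, $p$ and $q$ are primes, and $\pi_2(N)$ is the number of integers $pq\leq N$.

\begin{theorem}\label{th:compact}
Let $\Gamma$ be a co-compact lattice in $SL(2,\R)$. For every $x\in X$ and every $f\in C(X)$,
$$
\lim_{N\to\infty}\frac1{\pi_2(N)}\sum_{pq\leq N,\ p\leq q}f(h_{pq}x)=\int_X f\,d\mu_X .
$$
\end{theorem}

In the non-compact case, let $\mu_x$ be the normalized length measure on the orbit of $x$ if $x$ is periodic for the flow, and let $\mu_x=\mu_X$ otherwise.

\begin{theorem}\label{th:cusp}
Let $\Gamma$ be a non-uniform lattice in $SL(2,\R)$ containing $-I$, for example $SL(2,\Z)$. For every $x\in X$ such that $\{h_nx:n\in\Z\}$ is infinite, and every $f\in C_c(X)$,
$$
\lim_{N\to\infty}\frac1{\pi_2(N)}\sum_{pq\leq N,\ p\leq q}f(h_{pq}x)=\int_X f\,d\mu_x .
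$$
\end{theorem}

\subsection{Outline of the proof and relation to earlier work}
Let $f$ have mean zero. As in \cite{FKR}, the Cauchy--Schwarz inequality reduces the problem to the sums $\sum_n f(h_{p_1n}x)f(h_{p_2n}x)$, with $p_1,p_2$ primes of comparable size. Up to a small error, such a sum is a linear combination of the integrals
$$
\int e(jt)f(h_{p_1t}x)f(h_{p_2t}x)\,dt,\qquad j\in\Z,\quad e(t)=e^{2\pi it}.
$$
The difficulty with $X\times X$ is that an orbit may stay near a closed orbit of the diagonal subgroup. We observe that this affects only the term $j=0$. That term is needed only on average over $p_1,p_2$, and on average it is a mean value of a Dirichlet polynomial.

For $j\neq0$ we prove a power saving (Proposition \ref{prop:twist}) in three steps.
\begin{enumerate}
\item Two nearby horocycle arcs differ by a quadratic shift of time. By mixing, the values of $f$ along them are almost orthogonal unless the shift is bounded. Bessel's inequality then shows that few arcs in a cluster can correlate with a given function $b$.
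\item We repeat this at a bounded number of scales. Up to the natural resolution there are about $L^4$ functions $e(\theta t)f(h_ty)$ on $[0,L]$ with $\theta\in[0,1]$, and we find that at most about $L^{1/2}$ of them correlate with $b$. In particular most of the $L$ frequencies $\theta$ never occur.
\item Take $b(t)=f(h_tz)$. Moving $z$ along the geodesic flow dilates the frequency and preserves $\mu_X$. So for a fixed $\theta$ which is not too small, most points $z$ correlate with no $y$ at all.
\end{enumerate}
This proves Theorem \ref{th:compact}. In the presence of cusps, the saving is a power of a quantity $\rho$, the length of the closed horocycles which approximate the orbit. It suffices when the smaller prime factor is less than a small power of $\rho$. When that factor exceeds a large power of $\rho$, we expand in Fourier series on the closed horocycles. The minor arcs are then textbook exponential sums. On the major arcs our type II estimate gives a saving against every Dirichlet character, so the Brun--Titchmarsh inequality is enough and no zeros of $L$-functions appear. The range between these two cases contains a negligible share of the semi-primes.

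The closest earlier work is \cite{FKR}. From it we take the reduction to type II sums, the division into major and minor arcs near a closed horocycle, and the idea of bounding character sums by a second use of the type II estimate, in the manner of \cite{BSZ}. We use none of its statements. We also do not need the theorems of \cite{LMW}, \cite{EMMV} and \cite{Ra1}, the analysis of commensurators, the equidistribution estimates uniform in the lattice, or the theorems of Huxley and Gallagher, all of which enter the proof in \cite{FKR}.

The shearing in step (1) is Ratner's \cite{Ra1}. Combining mixing with equidistribution to bound twisted integrals is due to Venkatesh \cite{Ve}, and Katz \cite{Ka} used mixing and polynomial divergence to bound the dimension of exceptional sets. Bessel's inequality is used as in the Hal\'asz--Montgomery method for large values, and high moments of a sum over primes as in \cite{MR}. The approximation by closed horocycles comes from \cite{SU,Stre}. We have not found steps (2) and (3) in the literature.

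\section{Reduction of the SPNT to bilinear sums}\label{sec:crit}

\subsection{The criterion}
We write $p\sim P$ for $P<p\leq2P$. For a bounded function $A$ on $[0,N]$ and $P\geq2$, put
$$
\Sigma_A(P,N)=\sum_{p\sim P}\ \sum_{q\leq N/p}A(pq),\qquad
S_A(P,N)=\sup_{|\gamma_p|\leq1}\ \frac PN\sum_{n\geq1}\Big|\frac1P\sum_{p\sim P,\ pn\leq N}\gamma_pA(pn)\Big|^2 .
$$
Extending the sum over $q$ to all integers and applying the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:CS}
|\Sigma_A(P,N)|\leq N\,S_A(P,N)^{1/2}.
\end{equation}

Let $\cL=\log\log N$, and let $\rho>0$ be a number which may depend on $N$. We call a power of two $P$ \emph{admissible} if $\cL^2\leq\log P\leq(\log N)/\cL$ and either
$$
P\leq\rho^{1/\cL}\quad\text{(first kind)}\qquad\text{or}\qquad P\geq\rho^{\cL}\quad\text{(second kind)}.
$$
Thus an admissible $P$ exceeds every fixed power of $\log N$, while $P=N^{o(1)}$.

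\begin{proposition}\label{prop:crit}
Let $A$ be a bounded function on $[0,\infty)$. Suppose that, uniformly over admissible $P$,
\begin{equation}\label{eq:goal}
\Sigma_A(P,N)=o\Big(\frac N{\log P\log N}\Big)\qquad\text{as }N\to\infty.
\end{equation}
Then $\sum_{pq\leq N,\,p\leq q}A(pq)=o(\pi_2(N))$.
\end{proposition}

\begin{proof}
By Landau's theorem, $\pi_2(N)\sim N\cL/\log N$. If $p\leq\sqrt N$ and there is no admissible $P$ with $p\sim P$, then $\log\log p$ lies in one of three intervals of length $O(\log\cL)$. By Mertens' theorem the sum of $1/p$ over these primes is $O(\log\cL)$. Each contributes $O(N/(p\log N))$, so together they contribute $o(\pi_2(N))$. For the other $p$, dropping the condition $q\geq p$ adds only $N^{o(1)}$ terms. It remains to sum \eqref{eq:goal} over $P$, using $\sum_P1/\log P\ll\cL$.
\end{proof}

\subsection{Classical estimates}
We shall use the following standard facts; for (b)--(e) see \cite{IK,GK}. For a polynomial or a matrix, $|\cdot|$ is the largest modulus of a coefficient.
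\begin{enumerate}
\item[(a)] If $Q\neq0$ is a real polynomial of degree at most $d\leq3$, then $\{r\in[0,1]:|Q(r)|\leq\sigma|Q|\}$ is a union of $O(1)$ intervals of total length $O(\sigma^{1/d})$.
\item[(b)] (Mean value theorem.) $\int_{-T}^T|\sum_{n\leq M}\beta_nn^{-i\tau}|^2d\tau\ll(T+M)\sum_n|\beta_n|^2$.
\item[(c)] (Van der Corput.) Let $\Theta$ be real and smooth on an interval $I$. If $\Theta'$ is monotone and $|\Theta'|\geq\lambda$, then $\int_Ie(\Theta)\ll1/\lambda$. If $\lambda\leq|\Theta''|\leq\Lambda\lambda$, then $\sum_{n\in I}e(\Theta(n))\ll\Lambda|I|\lambda^{1/2}+\lambda^{-1/2}+1$.
\item[(d)] (Vinogradov.) If $(b,m)=1$ and $|\beta-b/m|\leq m^{-2}$, then
$$\sum_{|n|\leq Y}\min\big(M,\|n\beta\|_{\R/\Z}^{-1}\big)\ll(Y/m+1)(M+m\log m).$$
\item[(e)] (Brun--Titchmarsh.) An interval of length $Y\geq2m$ contains $O\big(Y/(\varphi(m)\log(Y/m))\big)$ primes in each reduced class modulo $m$. Here $\varphi$ is Euler's function.
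\end{enumerate}

\section{Twisted integrals for pairs of horocycle orbits}\label{sec:twist}

Let $G=SL(2,\R)$, let $\Gamma$ be as in Theorem \ref{th:compact} or Theorem \ref{th:cusp}, and put
$$
h_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_\lambda=\begin{pmatrix}\lambda^{1/2}&0\\0&\lambda^{-1/2}\end{pmatrix},\qquad\text{so that}\quad a_\lambda h_t=h_{\lambda t}a_\lambda .
$$
A right-invariant Riemannian metric on $G$ induces a metric $d$ on $X$, and $d(gy,gy')\ll|g|^2d(y,y')$. We write $\|F\|$ for the supremum of $|F|$ plus the Lipschitz constant of $F$.

By uniform approximation, it is enough to prove both theorems for a real function $f$ which is \emph{smooth, constant outside a compact set, bounded by $1$, and has $\int f\,d\mu_X=0$}. We fix such an $f$. Unless we say otherwise, implied constants depend only on $\Gamma$ and $f$.

Choose one point $x_i$ on each of the finitely many closed horocycles of length $1$; there are none if $X$ is compact. Let $V(y)\subset\R^2\setminus\{0\}$ be the set of first columns of the matrices $g$ such that $y=gx_i$ for some $i$. For $\Gamma=SL(2,\Z)$ these are the primitive vectors of the lattice $y$. Let $\alpha(y)$ be the minimum of $1$ and the sup-norms of the vectors in $V(y)$. Since $V(gy)=gV(y)$, the function $\log\alpha$ is Lipschitz. The following facts are standard consequences of reduction theory: $V(y)$ has finite intersection with every bounded set, $\mu_X\{\alpha<\eta\}\ll\eta^2$, and the injectivity radius at $y$ is $\gg\alpha(y)^2$. For $L>0$ define
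\begin{equation}\label{eq:rho}
\rho(y,L)=L\,\alpha(a_L^{-1}y)^2=\min\Big\{L,\ \min_{(u,v)\in V(y)}\max(u^2,L^2v^2)\Big\}.
\end{equation}
If $X$ is compact then $\rho(y,L)=L$. In general, for $L'\leq L$ and $\frac12\leq\lambda\leq2$,
\begin{equation}\label{eq:mono}
(L'/L)^2\rho(y,L)\leq\rho(y,L')\leq\rho(y,L),\qquad\rho(a_\lambda y,L)\geq\tfrac12\rho(y,L).
\end{equation}
A point $y$ has period $s$ if and only if $(\sqrt s,0)\in V(y)$. In that case $y=a_sh_\xi x_i$ for some $\xi$ and $i$, so $\rho(y,s)\gg s$. If $y$ is not periodic, then $\rho(y,L)\to\infty$ as $L\to\infty$.

The aim of this section is the following estimate.

\begin{proposition}\label{prop:twist}
There is $\delta_0>0$ with the following property. Let $y,y'\in X$ and $T>0$, and suppose that $1\leq R\leq\min(\rho(y,T),\rho(y',T))$. Then for every bounded Lipschitz $F$ and every real $\theta$ with $|\theta|\geq R^{-\delta_0}$,
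$$
\frac1T\int_0^Te(\theta t)F(h_ty)f(h_ty')\,dt\ll\|F\|R^{-\delta_0}.
$$
\end{proposition}

\subsection{Mixing and equidistribution}
All the dynamics we need is contained in two classical estimates. There is $\kappa\in(0,\frac14]$ such that
\begin{equation}\label{eq:mix}
\mathcal C(s):=\int_Xf(h_sz)f(z)\,d\mu_X(z)\ll(1+|s|)^{-\kappa},
\end{equation}
and such that, for all $y\in X$, $L>0$ and all bounded Lipschitz $F:[0,1]\times X\to\C$,
\begin{equation}\label{eq:equi}
\int_0^1F(r,h_{Lr}y)\,dr=\int_0^1\!\!\int_XF\,d\mu_X\,dr+O\big(\|F\|\rho(y,L)^{-\kappa}\big).
\end{equation}
For \eqref{eq:mix} see \cite{Ra2}. For $F$ independent of $r$, and with the $C^4$ norm in place of $\|F\|$, the estimate \eqref{eq:equi} is \cite[Lemma 9.4]{Ve} in the compact case and \cite[Theorem 1]{Str} in the non-compact case. The latter is stated in terms of $Le^{-\mathrm{dist}(a_L^{-1}y)}$, where dist is the hyperbolic distance to a base point, and this quantity is $\asymp\rho(y,L)$.

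The form \eqref{eq:equi} follows after decreasing $\kappa$ twice. First, convolution with a bump function of radius $\sigma$ on $G$ changes $F$ by $O(\sigma\|F\|)$ and makes its $C^4$ norm $O(\sigma^{-4}\|F\|)$. This gives the Lipschitz version for $F$ independent of $r$. By \eqref{eq:mono}, the same error term is then valid for the integral over any interval $[0,r_0]\subset[0,1]$, and hence over any subinterval. For general $F$, cut $[0,1]$ into $n$ equal parts and freeze the first variable on each. The error is $O(\|F\|(1/n+n\rho^{-\kappa}))$, and we take $n=\lceil\rho^{\kappa/2}\rceil$.

We record one consequence. For $0<\eta\leq1$ and $\ell,L>0$,
\begin{equation}\label{eq:nondiv}
\frac1L\big|\{t\in[0,L]:\rho(h_ty,\ell)<\eta^2\ell\}\big|\ll\eta^2+\big(\ell/\rho(y,L)\big)^\kappa .
\end{equation}
Indeed, the condition on $t$ says that $\alpha(h_{t/\ell}a_\ell^{-1}y)<\eta$. The function $F=\min(1,\max(0,\log_2(2\eta/\alpha)))$ equals $1$ on $\{\alpha<\eta\}$, and satisfies $\|F\|\ll1$ and $\int F\,d\mu_X\ll\eta^2$. Now apply \eqref{eq:equi}, noting that $\rho(a_\ell^{-1}y,L/\ell)=\rho(y,L)/\ell$.

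\subsection{Almost orthogonality of sheared arcs}
Put $\eps=\kappa/3$. We identify a pair $\zeta=(\omega,Q)$, where $\omega\in\R$ and $Q$ is a real polynomial of degree at most $2$, with a point of $\R^4$, and we use the sup-norm there.

\begin{lemma}\label{lem:bessel}
There is $C_1>0$ with the following property. Let $\rho=\rho(y,L)\geq1$ and put
$$\psi_\zeta(r)=e(\omega r)f(h_{Lr+Q(r)}y),\qquad r\in[0,1].$$
For every measurable $b$ with $|b|\leq1$ and every $0<\eta\leq1$, the set of $\zeta$ with $|\zeta|\leq\rho^\eps$ and $|\int_0^1b\,\psi_\zeta|\geq\eta$ can be covered by $O(\eta^{-C_1})$ unit cubes.
\end{lemma}

\begin{proof}
Let $|\zeta|,|\zeta'|\leq\rho^\eps$ and $D=|\zeta-\zeta'|\geq1$. We apply \eqref{eq:equi} to
$$F(r,z)=e((\omega-\omega')r)f(h_{Q(r)}z)f(h_{Q'(r)}z),$$
where $\zeta'=(\omega',Q')$. Since $\|F\|\ll\rho^{2\eps}$ and $\rho^{2\eps-\kappa}=\rho^{-\eps}\ll1/D$, we get
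$$
\int_0^1\psi_\zeta\overline{\psi_{\zeta'}}=\int_0^1e((\omega-\omega')r)\,\mathcal C\big(Q(r)-Q'(r)\big)\,dr+O(1/D).
$$
If $|Q-Q'|\geq D^{1/2}$, then by (a) we have $|Q(r)-Q'(r)|\geq D^{1/4}$ outside a set of measure $O(D^{-1/8})$, and we use \eqref{eq:mix}. Otherwise $|\omega-\omega'|=D$. As $\mathcal C$ and its derivative are bounded, integration by parts then bounds the integral by $O(D^{-1/2})$. In both cases
$$\int_0^1\psi_\zeta\overline{\psi_{\zeta'}}\ll D^{-\kappa/4}.$$
In particular this inner product has modulus at most $\eta^2/2$ once $D\geq D_0$, where $D_0\asymp\eta^{-8/\kappa}$.

Let $\zeta_1,\dots,\zeta_n$ be $D_0$-separated points of the set in question. For suitable $\gamma_j$ of modulus one,
$$
n\eta\leq\int_0^1b\sum_j\gamma_j\psi_{\zeta_j}\leq\Big\|\sum_j\gamma_j\psi_{\zeta_j}\Big\|_{L^2}\leq\big(n+n^2\eta^2/2\big)^{1/2}.
$$
Hence $n\leq2\eta^{-2}$, and the set is covered by $O(\eta^{-2}D_0^4)$ unit cubes.
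\end{proof}

\subsection{Counting the arcs which correlate with a given function}
For a measurable $b:\R\to\C$ with $|b|\leq1$, let $E(b,L,\eta)$ be the set of $(\theta,y)\in\R\times X$ such that
$$
\rho(y,L)\geq\eta^2L\qquad\text{and}\qquad\Big|\frac1L\int_0^Lb(t)e(\theta t)f(h_ty)\,dt\Big|\geq\eta .
$$
We give $\R\times X$ the metric
$$
d_L\big((\theta,y),(\theta',y')\big)=L\max\big(|\theta-\theta'|,\ d(a_L^{-1}y,a_L^{-1}y')\big).
$$
Let $\cN(L,\eta)$ be the largest size of a subset of $E(b,L,\eta)\cap(I\times X)$ which is $1$-separated for $d_L$, the maximum being taken over all $b$ and all intervals $I$ of length $1$.

\begin{proposition}\label{prop:count}
There is $C_2>0$ such that $\cN(L,\eta)\ll\eta^{-C_2}L^{1/2}$ for all $L\geq1$ and $0<\eta\leq1$.
\end{proposition}

\begin{proof}
On $E(b,L,\eta)$ the injectivity radius at $a_L^{-1}y$ is $\gg\eta^2$. Comparing volumes, we get
\begin{equation}\label{eq:trivial}
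\cN(L,\eta)\ll\eta^{-6}L^4 .
\end{equation}
Put $J=L^{\eps/4}$ and $\ell=L/J$. We will show that, for some constant $C$,
\begin{equation}\label{eq:rec}
\cN(L,\eta)\ll\eta^{-C}\big(1+\cN(\ell,\eta/2)\big).
\end{equation}
The proposition follows by applying \eqref{eq:rec} $k$ times, where $(1-\eps/4)^k\leq1/8$, and then \eqref{eq:trivial}. Since $\cN$ is non-increasing in $\eta$, we may assume throughout that $\eta$ is less than a small constant. We may also assume that
\begin{equation}\label{eq:J}
J\geq\eta^{-2-2/\kappa}\geq\eta^{-10},
\end{equation}
as otherwise \eqref{eq:rec} follows from \eqref{eq:trivial}. Let $\mathcal S\subset E(b,L,\eta)\cap(I\times X)$ be $1$-separated.

\smallskip
\emph{Step 1: passing to a shorter arc.} Let $(\theta,y)\in\mathcal S$. Up to $O(1/J)$, the average of $b(t)e(\theta t)f(h_ty)$ over $[0,L]$ is the mean, over $t\in[0,L]$, of its averages over $[t,t+\ell]$. These shorter averages therefore have modulus at least $\eta/2$ for a set of $t$ of measure at least $\eta L/3$. By \eqref{eq:nondiv} and \eqref{eq:J}, the set of $t$ with $\rho(h_ty,\ell)<\eta^2\ell$ has measure $O(\eta^2L)$. Hence
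\begin{equation}\label{eq:sub}
(\theta,h_ty)\in E\big(b(t+\cdot),\ell,\eta/2\big)
\end{equation}
for a set of $t\in[0,L]$ of measure at least $\eta L/4$. We can thus fix one $t$ for which \eqref{eq:sub} holds for at least $\eta|\mathcal S|/4$ points of $\mathcal S$. Take a maximal $1$-separated subset, for $d_\ell$, of the resulting points $(\theta,h_ty)$. This divides these points of $\mathcal S$ into at most $\cN(\ell,\eta/2)$ clusters, each of which has a centre $(\theta_0,y_0)\in\mathcal S$ and consists of points with
$$d_\ell\big((\theta,h_ty),(\theta_0,h_ty_0)\big)<1.$$
It remains to show that each cluster has $O(\eta^{-C_1})$ points.

\smallskip
\emph{Step 2: the size of a cluster.} For $(\theta,y)$ in the cluster, $\omega=L(\theta-\theta_0)$ satisfies $|\omega|\leq J$. Since $a_L^{-1}=(h_{-t/L}a_J^{-1})\,a_\ell^{-1}h_t$ and $|h_{-t/L}a_J^{-1}|^2\ll J$, we also have $d(a_L^{-1}y,a_L^{-1}y_0)\ll J/\ell=J^2/L$. So we can write
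$$
a_L^{-1}y=\exp(W/L)\,a_L^{-1}y_0,\qquad W=\begin{pmatrix}w_1&w_2\\w_3&-w_1\end{pmatrix},\quad|W|\ll J^2 .
$$
The upper right entry of $h_rWh_{-r}$ is $Q(r)=w_2-2w_1r-w_3r^2$. Conjugation by $a_L$ multiplies that entry by $L$ and does not increase the others. As $\exp(W/L)=I+W/L+O(J^4/L^2)$, for $r\in[0,1]$ we get
$$
g_r:=a_Lh_r\exp(W/L)h_{-r}a_L^{-1}=h_{Q(r)}+O(J^4/L)=\big(I+O(J^6/L)\big)h_{Q(r)} .
$$
Now $h_{Lr}y=g_rh_{Lr}y_0$, and so
$$
f(h_{Lr}y)=f(h_{Lr+Q(r)}y_0)+O(J^6/L).
$$
The error is less than $\eta/2$, by \eqref{eq:J} and because $L=J^{4/\eps}\geq J^{48}$. Moreover $\zeta=(\omega,Q)$ satisfies $|\zeta|\ll J^2$, whereas $\rho(y_0,L)^\eps\geq\eta^{2\eps}J^4\geq J^3$. So $\zeta$ belongs to the set of Lemma \ref{lem:bessel}, taken for the point $y_0$, the function $b(Lr)e(\theta_0Lr)$ and the level $\eta/2$. Finally, two points of the cluster with parameters $\zeta,\zeta'$ are at $d_L$-distance $O(|\zeta-\zeta'|)$. Since $\mathcal S$ is $1$-separated, a unit cube contains the parameters of $O(1)$ points. The lemma now gives the required bound, and \eqref{eq:rec} follows.
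\end{proof}

\subsection{Proof of Proposition \ref{prop:twist}}
Assume $\|F\|\leq1$. Put $L=R^{\kappa/4}$ and $\eta=L^{-1/(4C_2+8)}$, and define $\delta_0$ by $\eta=R^{-\delta_0}$. Then $|\theta|\geq L^{-1/4}$. Consider the maximal function
$$
\cM(z)=\sup\Big\{\Big|\frac1L\int_0^Le(\theta t)F(h_tz)f(h_tz')\,dt\Big|\ :\ \rho(z',L)\geq\eta^2L\Big\},
$$
with $\sup\emptyset=0$. It satisfies $0\leq\cM\leq1$ and $\|\cM\|\ll L^2$. We claim that $\int\cM\,d\mu_X\ll\eta$.

Fix $z$, put $b(t)=F(h_tz)$, and let $\lambda\in[1,1+c\eta]$, where $c$ is a small constant. Suppose that $\cM(a_\lambda z)>\eta$, choose a point $z'$ which witnesses this, and put $z''=a_\lambda^{-1}z'$. Replacing $t$ by $\lambda t$ gives
\begin{align*}
\frac1L\int_0^Le(\theta t)F(h_ta_\lambda z)f(h_tz')\,dt
&=\frac\lambda L\int_0^{L/\lambda}e(\lambda\theta t)F(a_\lambda h_tz)f(a_\lambda h_tz'')\,dt\\
&=\frac1L\int_0^Lb(t)e(\lambda\theta t)f(h_tz'')\,dt+O(c\eta).
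\end{align*}
In view of \eqref{eq:mono}, it follows that $(\lambda\theta,z'')\in E(b,L,\eta/2)$. By Proposition \ref{prop:count}, the projection of $E(b,L,\eta/2)$ to $\R$ meets each unit interval in a set covered by $O(\eta^{-C_2}L^{1/2})$ intervals of length $2/L$. Therefore the set of $\lambda\in[1,1+c\eta]$ with $\cM(a_\lambda z)>\eta$ has measure
$$
\ll(1+|\theta|^{-1})\,\eta^{-C_2}L^{-1/2}\ll\eta^{-C_2}L^{-1/4}=\eta^2 .
$$
We integrate over $z$ and use that $a_\lambda$ preserves $\mu_X$. This gives $\mu_X\{\cM>\eta\}\ll\eta$, which proves the claim.

Averaging over the intervals $[t,t+L]$, we bound the integral in the proposition by
$$
\frac1T\int_0^T\cM(h_ty)\,dt+\frac1T\big|\{t\in[0,T]:\rho(h_ty',L)<\eta^2L\}\big|+O(L/T).
$$
By \eqref{eq:equi}, \eqref{eq:nondiv} and $T\geq R$, this is $\ll\eta+L^2R^{-\kappa}+(L/R)^\kappa\ll\eta$. \qed

\section{Type II sums for the horocycle flow}\label{sec:II}

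\begin{proposition}\label{prop:II}
There is $\delta>0$ with the following property. Let $x\in X$ and $A(t)=f(h_tx)$. If $2\leq P\leq\rho(x,N)^\delta$, then
$$
S_A(P,N)\ll P^{-\delta}\log N,
$$
and the implied constant does not depend on $x$.
\end{proposition}

Proposition \ref{prop:twist} will allow us to replace the sum over $n$ by an integral. To estimate the integral we need the following bound for Mellin transforms.

\begin{lemma}\label{lem:mellin}
There is $\delta_1\in(0,\frac12)$ with the following property. If $\rho=\rho(x,N)\geq1$, then on $[0,N]$ we can write $f(h_tx)=B(t)+B_0(t)$, where $\|B\|\ll1$,
$$
\frac1N\int_0^N|B_0|^2\ll\rho^{-\delta_1}\qquad\text{and}\qquad\sup_{\tau\in\R}\Big|\int_0^1B(Nr)r^{i\tau}dr\Big|\ll N^{-\delta_1}.
$$
\end{lemma}

We first deduce the proposition from the lemma. A reader interested only in co-compact lattices can skip \S\ref{sec:closed} and the second case in \S\ref{sec:mellin}.

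\subsection{Proof of Proposition \ref{prop:II}}
Let $\delta=\min(\delta_0/3,\delta_1/4)$ and $\rho=\rho(x,N)$. We may assume that $P$, and hence $\rho$, is large. Given $|\gamma_p|\leq1$, put
$$Z(t)=\frac1P\sum_{p\sim P,\ pt\leq N}\gamma_pA(pt).$$

\emph{From the sum to the integral.} Fix $p_1,p_2\sim P$, and put $T=N/\max(p_1,p_2)$ and $Y(t)=A(p_1t)A(p_2t)$. Then $\|Y\|\ll P$. Let $H=\lceil P^2\rceil$. The Fej\'er kernel $\mathcal F(t)=\sum_{|j|<H}(1-|j|/H)e(jt)$ is non-negative, has mean one, and satisfies $\int_{-1/2}^{1/2}|t|\mathcal F(t)\,dt\ll(\log H)/H$. Hence
$$
\sum_{1\leq n\leq T}Y(n)=\int_0^TY(t)\mathcal F(t)\,dt+O(TP^{-1/2}).
$$
Let $\lambda=p_1/p_2$. For $j\neq0$ we have
$$
\int_0^Te(jt)Y(t)\,dt=\frac1{p_2}\int_0^{p_2T}e(jt/p_2)\,(f\circ a_\lambda)(h_ta_\lambda^{-1}x)\,f(h_tx)\,dt\ll T\rho^{-\delta_0}\leq TP^{-3}.
$$
Here we used Proposition \ref{prop:twist} with $R=\rho/8$, which is allowed by \eqref{eq:mono} and because $|j/p_2|\geq1/(2P)\geq R^{-\delta_0}$. Summing over $j$ and then over $p_1,p_2$, we obtain
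\begin{equation}\label{eq:sumint}
\frac PN\sum_{n\geq1}|Z(n)|^2=\int_0^1|Z(Nr/P)|^2dr+O(P^{-1/2}).
\end{equation}

\emph{The integral.} Write $A=B+B_0$ as in Lemma \ref{lem:mellin}. By Minkowski's inequality, $B_0$ contributes $O(\rho^{-\delta_1/2})$ to the $L^2[0,1]$ norm of $Z(Nr/P)$. Put $g(r)=B(Nr)1_{[0,1]}(r)$. The contribution of $B$ to $Z(Nr/P)$ is the bounded function $g^*(r)=\frac1P\sum_{p\sim P}\gamma_pg(pr/P)$. With
$$
\hat g(\tau)=\int_0^1g(r)r^{i\tau}dr,\qquad\cD(\tau)=\frac1P\sum_{p\sim P}\gamma_p(p/P)^{-1-i\tau},
$$
Plancherel's formula in the variable $\log r$ gives
$$\int_\R|\hat g|^2\ll1,\qquad\int_0^1|g^*(r)|^2r\,dr=\frac1{2\pi}\int_\R|\hat g|^2|\cD|^2 .$$
Let $k=\lceil3\log N/\log P\rceil\leq4\log N/\log P$. Then $\cD(\tau)^k=P^{ik\tau}\sum_{n\leq(2P)^k}\beta_nn^{-i\tau}$, where $\sum|\beta_n|\leq1$ and, by unique factorization, $|\beta_n|\leq k!P^{-k}$. So (b) gives $\int_{|\tau|\leq P^k}|\cD|^{2k}\ll2^kk!$. In this range of $\tau$ we use $\hat g(\tau)\ll N^{-\delta_1}$. For $|\tau|>P^k\geq N^3$ we use $|\cD|\leq1$ and the bound $\hat g(\tau)\ll N/|\tau|$, which comes from integration by parts. Thus
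$$\int_\R|\hat g|^2|\cD|^{2k}\ll2^kk!\,N^{-2\delta_1},$$
and by H\"older's inequality
$$
\int_\R|\hat g|^2|\cD|^2\ll\big(2^kk!\,N^{-2\delta_1}\big)^{1/k}\ll P^{-\delta_1/2}\log N .
$$
Treating $r\leq P^{-\delta_1/4}$ trivially, we conclude that $\int_0^1|g^*|^2dr\ll P^{-\delta_1/4}\log N$. Together with \eqref{eq:sumint}, this proves the proposition. \qed

\subsection{Approximation by closed horocycles}\label{sec:closed}
Suppose that $N\geq1$ and $\rho=\rho(x,N)<N$. By \eqref{eq:rho} we can write
$$
x=\begin{pmatrix}u&u'\\v&v'\end{pmatrix}x_i\qquad\text{with}\qquad\max(u^2,N^2v^2)=\rho .
$$
Put $U(t)=u+tv$ and $\phi(t)=(u'+tv')/U(t)$. Then $|U|\leq2\sqrt\rho$ on $[0,N]$. Where $U\neq0$ we have
\begin{equation}\label{eq:LDU}
\phi'=U^{-2},\qquad h_tx=\begin{pmatrix}1&0\\v/U(t)&1\end{pmatrix}a_{U(t)^2}\,h_{\phi(t)}\,x_i ,
\end{equation}
since $-I$ acts trivially on $X$. The function
$$
\Phi(U,\xi)=f(a_{U^2}h_\xi x_i)=\sum_{k\in\Z}c_k(U)e(k\xi)
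$$
describes $f$ on the closed horocycle of length $U^2$. Fix $u_0>0$ such that $f$ is constant on $\{\alpha\leq u_0\}$. Then $\Phi$ is constant for $|U|\leq u_0$, and we extend it to $U=0$ by that constant. We have $\partial_U\Phi\ll1$, $\partial_\xi\Phi\ll U^2$ and $\partial_\xi^2\Phi\ll U^4$. Hence $|c_k|\leq1$ and $c_k'\ll1$ for all $k$, and
\begin{equation}\label{eq:ck}
c_k(U)\ll U^4/k^2,\qquad c_k(U)=0\ \text{ if }|U|\leq u_0\qquad(k\neq0).
\end{equation}
By \eqref{eq:equi}, also $c_0(U)\ll|U|^{-2\kappa}$. If $\rho\geq1$, then $|U(t)|\geq\rho^{1/4}$ for all $t\in[0,N]$ outside an interval of length $O(N\rho^{-1/4})$. So
\begin{equation}\label{eq:c0}
c_0(U(t))\ll\rho^{-\kappa/2}\quad\text{for $t\in[0,N]$ outside an interval of length }O(N\rho^{-1/4}).
\end{equation}
Next,
\begin{equation}\label{eq:approx}
f(h_tx)=\Phi(U(t),\phi(t))+O(|v|).
\end{equation}
This follows from \eqref{eq:LDU} if $|U(t)|\geq u_0$, and it is trivial if $|v|\geq u_0$. In the remaining case both sides take the same constant value, because $(U(t),v)\in V(h_tx)$. We put
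$$
B(t)=f(h_tx)-c_0(U(t)),\qquad B_k(t)=c_k(U(t))\,e(k\phi(t)).
$$
By \eqref{eq:ck} and \eqref{eq:approx}, for $H\geq1$ and $t\in[0,N]$,
\begin{equation}\label{eq:fourier}
B(t)=\sum_{0<|k|\leq H}B_k(t)+O\big(\rho^2/H+\sqrt\rho/N\big).
\end{equation}
Note that the amplitude $c_k(U(t))$ has total variation $O(\sqrt\rho)$ on $[0,N]$.

\subsection{Proof of Lemma \ref{lem:mellin}}\label{sec:mellin}
\emph{Case 1: $\rho\geq N^{1/20}$.} We take $B_0=0$. Let $m_\tau=|\int_0^1r^{i\tau}f(h_{Nr}x)\,dr|$. For $0\leq s\leq\rho^\eps$, a change of variable gives
$$
\Big|\int_0^1r^{i\tau}f(h_{Nr+sr}x)\,dr\Big|=m_\tau+O(s/N).
$$
So either $m_\tau\ll\rho^\eps/N$, or all the points $\zeta=(0,Q)$ with $Q(r)=sr$ and $0\leq s\leq\rho^\eps$ lie in the set of Lemma \ref{lem:bessel} for $b(r)=r^{i\tau}$ and $\eta=m_\tau/2$. In the second case $\rho^\eps\ll m_\tau^{-C_1}$. Either way $m_\tau$ is bounded by a negative power of $N$.

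\smallskip
\emph{Case 2: $\rho<N^{1/20}$.} We take $B$ as in \S\ref{sec:closed} and $B_0(t)=c_0(U(t))$. The bound for $B_0$ follows from \eqref{eq:c0}. In view of \eqref{eq:fourier} with $H=N^{3/20}$, it is enough to show that for $k\neq0$ and $\tau\in\R$,
\begin{equation}\label{eq:osc}
\int_0^1c_k(U(Nr))\,e(\Theta(r))\,dr\ll N^{-1/4},\qquad\text{where }\Theta(r)=k\phi(Nr)+\tau\log r .
\end{equation}
We have $\Theta'(r)=Q(r)/(rU(Nr)^2)$, with
$$Q(r)=\tau u^2+(Nk+2\tau uNv)\,r+\tau N^2v^2r^2 .$$
If the first and last coefficients are less than $N/3$ in modulus, then $|2\tau uNv|<2N/3$, so the middle one exceeds $N/3$. Thus $|Q|\geq N/3$ in all cases. By (a), outside $O(1)$ intervals of total length $O(N^{-1/4})$ we have $|\Theta'|\gg N^{1/2}/\rho$. As $\Theta'$ is a rational function of bounded degree, the rest of $[0,1]$ splits into $O(1)$ intervals on which it is monotone. By (c) and integration by parts, each of them contributes $O(\rho^{3/2}N^{-1/2})$. This proves \eqref{eq:osc}. \qed

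\section{The co-compact case: proof of Theorem \ref{th:compact}}\label{sec:compact}

Let $A(t)=f(h_tx)$ and $\rho=\rho(x,N)$. For any $\Gamma$ as in Section \ref{sec:twist}, if $P$ is admissible of the first kind and $N$ is large, then \eqref{eq:CS} and Proposition \ref{prop:II} give
\begin{equation}\label{eq:first}
\Sigma_A(P,N)\ll N\big(P^{-\delta}\log N\big)^{1/2}\ll N(\log N)^{-3}.
\end{equation}
This implies \eqref{eq:goal} for such $P$. When $X$ is compact we have $\rho=N$, so every admissible $P$ is of the first kind. Proposition \ref{prop:crit} completes the proof. \qed

\section{The non-compact case: proof of Theorem \ref{th:cusp}}

Fix $x$ with $\{h_nx:n\in\Z\}$ infinite, and let $\rho=\rho(x,N)$. From now on $N$ is large and implied constants may depend on $x$. If there is an admissible $P$ of the second kind, then $\rho=N^{o(1)}$, and the notation of \S\ref{sec:closed} applies.

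\begin{proposition}\label{prop:second}
The estimate \eqref{eq:goal} holds for $B(t)=f(h_tx)-c_0(U(t))$, uniformly over admissible $P$ of the second kind.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:cusp}]
We check the hypothesis of Proposition \ref{prop:crit} for $A(t)=f(h_tx)-\int f\,d\mu_x$.

Suppose that $x$ is periodic, of period $s$. For large $N$ the minimum in \eqref{eq:rho} is attained at $(u,v)=(\pm\sqrt s,0)$. So there is no admissible $P$ of the first kind, and $c_0(U(t))=\int f\,d\mu_x$. Thus $A=B$, and Proposition \ref{prop:second} applies.

Suppose that $x$ is not periodic. Then $A(t)=f(h_tx)$ and $\rho\to\infty$. For $P$ of the first kind we have \eqref{eq:first}. For $P$ of the second kind, \eqref{eq:c0} and the Brun--Titchmarsh inequality show that $A-B=c_0(U(\cdot))$ contributes $O(\rho^{-\kappa/2}N/(\log P\log N))$ to $\Sigma_A(P,N)$. We conclude by Proposition \ref{prop:second}.
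\end{proof}

It remains to prove Proposition \ref{prop:second}. Let $P$ be admissible of the second kind, and put
$$
K=(2+\rho)\log N,\qquad M=N/P .
$$
Then $K=P^{o(1)}$ and $P=N^{o(1)}$. Since $|v|\leq\sqrt\rho/N\to0$ and $V(x)$ has no points near the origin, $|u|\gg1$. By Dirichlet's theorem there is a reduced fraction $b/m$, independent of $P$, with
$$
1\leq m\leq N/K^{160},\qquad|u^{-2}-b/m|\leq K^{160}/(mN).
$$
We say that we are on a \emph{major arc} if $|v|\leq K^{130}/N^2$ and $m\leq K^{160}$, and on a \emph{minor arc} otherwise.

\subsection{Minor arcs}
We show that
\begin{equation}\label{eq:minor}
S_{B_k}(P,N)\ll K^{-16}\qquad\text{for }0<|k|\leq K^5 .
\end{equation}
By \eqref{eq:CS} and \eqref{eq:fourier} with $H=K^5$, this gives $\Sigma_B(P,N)\ll NK^{-3}\leq N(\log N)^{-3}$, which is enough. Expanding the square, we have
$$
S_{B_k}(P,N)\leq\frac1{PN}\sum_{p_1,p_2\sim P}|\sigma(p_1,p_2)|,\qquad\sigma(p_1,p_2)=\sum_{n\leq N/\max(p_1,p_2)}B_k(p_1n)\overline{B_k(p_2n)} .
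$$

\emph{The case $|v|>K^{130}/N^2$.} The pairs with $|p_1-p_2|\leq PK^{-20}$ contribute $O(K^{-20})$. For any other pair, write $U_j=U(p_jt)$. The phase $\Theta(t)=k\phi(p_1t)-k\phi(p_2t)$ satisfies
$$
\Theta''(t)=-2kv\,\frac{p_1^2U_2^3-p_2^2U_1^3}{U_1^3U_2^3}.
$$
The numerator of the fraction is a cubic in $t$, whose value at $0$ has modulus $|p_1^2-p_2^2||u|^3\gg P^2K^{-20}$. By (a), it has modulus $\gg P^2K^{-80}$ on $[0,M]$, outside $O(1)$ intervals of total length $O(MK^{-20})$. We discard these intervals. By \eqref{eq:ck} we may also discard the two intervals on which $|U_1|\leq u_0$ or $|U_2|\leq u_0$. On the $O(1)$ intervals which remain in the range of summation,
$$
\lambda\ll|\Theta''|\ll K^{88}\lambda,\qquad\text{where }\lambda=|v|P^2K^{-83}.
$$
Here $K^{47}M^{-2}\leq\lambda\leq N^{-1+o(1)}$. So by (c), the sum of $e(\Theta(n))$ over any subinterval is $O(MK^{-23})$. The amplitude has total variation $O(K)$, and partial summation gives $\sigma(p_1,p_2)\ll MK^{-20}$. This proves \eqref{eq:minor}.

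\smallskip
\emph{The case $|v|\leq K^{130}/N^2$ and $m>K^{160}$.} On $[0,N]$ we now have
\begin{equation}\label{eq:linear}
U(t)=u+O(K^{130}/N),\qquad\phi'(t)=u^{-2}+O(K^{130}/N).
\end{equation}
So $B_k(t)e(-kt/u^2)$ has modulus at most $1$ and total variation $O(K^{135})$. By partial summation,
$$\sigma(p_1,p_2)\ll K^{135}\min\big(M,\|k(p_1-p_2)/u^2\|_{\R/\Z}^{-1}\big).$$
For fixed $p_1$, the numbers $k(p_1-p_2)$ are distinct integers of modulus at most $K^5P$. Hence (d) gives
$$
S_{B_k}(P,N)\ll\frac{K^{135}}N\Big(\frac{K^5P}m+1\Big)\big(M+m\log N\big)\ll K^{-20},
$$
because $K^{160}<m\leq N/K^{160}$. This again proves \eqref{eq:minor}.

\subsection{Major arcs}
Here $B$ is nearly periodic modulo $m$ on short intervals. We need the following bound for character sums along a closed horocycle.

\begin{lemma}\label{lem:char}
There is $\delta_2>0$ with the following property. Let $b,m$ be coprime positive integers, let $s=m/b$ and $\xi\in\R$, and put $\Psi(n)=\Phi(\sqrt s,\xi+bn/m)-c_0(\sqrt s)$. Then for every Dirichlet character $\chi$ modulo $m$,
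$$
\frac1{\varphi(m)}\sum_{n\bmod m}\chi(n)\Psi(n)\ll m^{-\delta_2}.
$$
\end{lemma}

\begin{proof}
We may assume that $m$ is large. As $\varphi(m)\gg m/\log m$, it is enough to save a power of $m$ over the bound $m$ for the sum.

Suppose that $s\leq m^{1/7}$. The modulus of the Gauss sum $\tau_j=\sum_{n\bmod m}\chi(n)e(jn/m)$ depends only on $(j,m)$, and $\sum_{j\bmod m}|\tau_j|^2=m\varphi(m)$. Hence $|\tau_j|^2\leq m\varphi(m)/\varphi(m/(j,m))\leq m\,(j,m)$. By \eqref{eq:ck}, the sum in the lemma is
$$
\ll\sum_{k\neq0}\frac{s^2}{k^2}|\tau_{kb}|\ll s^2m^{1/2}\leq m^{11/14}.
$$

Suppose that $s>m^{1/7}$. Then $c_0(\sqrt s)\ll m^{-\kappa/7}$, and $\Phi(\sqrt s,\xi+bn/m)=f(h_ny)$ for the point $y=a_sh_\xi x_i$, which has period $s$. Let $P_0=m^{\delta/8}$ and $N_0=2P_0m$. Since $\rho(y,N_0)\geq\rho(y,s)\gg m^{1/7}$, Proposition \ref{prop:II} applies to $y$, $P_0$ and $N_0$. There are $\gg P_0/\log m$ primes $p\sim P_0$ which do not divide $m$, and multiplication by each of them permutes the residues modulo $m$. The other primes have $\chi(p)=0$. Therefore
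$$
\Big|\sum_{n\leq m}\chi(n)f(h_ny)\Big|\ll\log m\sum_{n\leq m}\Big|\frac1{P_0}\sum_{p\sim P_0}\chi(p)f(h_{pn}y)\Big|\ll m\,P_0^{-\delta/2}(\log m)^{3/2},
$$
by the Cauchy--Schwarz inequality and Proposition \ref{prop:II} with $\gamma_p=\chi(p)$.
\end{proof}

Now suppose that we are on a major arc. As $u^{-2}\geq1/K$, we have $b\geq1$. Put $s=m/b$. By \eqref{eq:linear} and the choice of $b/m$, on $[0,N]$ we have
\begin{equation}\label{eq:major}
|U(t)|=\sqrt s+O(N^{-1/2}),\qquad\phi'(t)=b/m+O(K^{160}/N).
\end{equation}
We also have $m\to\infty$ as $N\to\infty$ through the major arcs. Indeed, if $x$ is not periodic, then $\rho\to\infty$ and $N|v|\to0$, so that $m\geq s\sim u^2=\rho$. If $x$ is periodic, then $b/m$ tends to the inverse of the period, which is irrational because $\{h_nx\}$ is infinite.

Let $\Delta=1/\lceil K^{170}\rceil$. Cut $(P,2P]\times(0,M]$ into $\Delta^{-2}$ boxes $I\times I'$ with $|I|=\Delta P$ and $|I'|=\Delta M$. On each box the product $pq$ varies by $O(\Delta N)$. The boxes which meet the hyperbola $pq=N$ thus contain $O(\Delta N)$ integer points in total. We discard them, and also the $O(P\log N)$ pairs with $q\mid m$. Note that $p>P>m$. On a box below the hyperbola, \eqref{eq:approx} and \eqref{eq:major} give
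$$
B(pq)=\Psi(pq)+O(K^{-9}),
$$
where $\Psi$ is as in Lemma \ref{lem:char}, with $\xi$ depending on the box. We expand $\Psi$ in Dirichlet characters on $(\Z/m\Z)^\times$. Lemma \ref{lem:char} and the Cauchy--Schwarz inequality give
$$
\sum_{p\in I,\ q\in I',\ q\nmid m}\Psi(pq)\ll m^{-\delta_2}\Big(\sum_\chi\Big|\sum_{p\in I}\chi(p)\Big|^2\Big)^{1/2}\Big(\sum_\chi\Big|\sum_{q\in I'}\chi(q)\Big|^2\Big)^{1/2}.
$$
By orthogonality and (e), and since $|I|/m=P^{1-o(1)}$,
$$
\sum_\chi\Big|\sum_{p\in I}\chi(p)\Big|^2=\varphi(m)\sum_{\substack{j\bmod m\\(j,m)=1}}\big|\{p\in I:p\equiv j\bmod m\}\big|^2\ll\Big(\frac{\Delta P}{\log P}\Big)^2 .
$$
In the same way, the corresponding sum for $I'$ is $O((\Delta M/\log N)^2)$. Summing over the boxes, we obtain
$$
\Sigma_B(P,N)\ll m^{-\delta_2}\frac N{\log P\log N}+NK^{-9}.
$$
As $m\to\infty$, this is \eqref{eq:goal}. Proposition \ref{prop:second}, and with it Theorem \ref{th:cusp}, is proved. \qed

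\end{document}
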